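\documentclass[reqno]{amsart}
\usepackage{amssymb,enumerate,mathrsfs}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\rg}{rg}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\Dom{\mathcal D}
\def\Err{\mathcal E}
\def\K{\mathcal K}
\def\M{\mathcal M}
\def\N{\mathcal N}
\def\W{\mathcal W}
\def\X{\mathcal X}
\def\Y{\mathcal Y}
\def\Z{\mathcal Z}
\def\Sch{\mathscr S}
\def\trb{\mathscr T}
\def\target{\mathscr G}
\def\KK{\mathfrak K}
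\def\Ext{\mathfrak E}
\def\gen{\mathfrak g}
\def\agen{\mathfrak a}
\def\eps{\varepsilon}
\def\bP{{}^b\!P}
\def\e{{\boldsymbol\eta}}
\def\minus{\setminus}

\begin{document}

\title[Boundary value problems]{Boundary value problems for elliptic wedge operators of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a boundary value problem for an elliptic wedge operator is Fredholm if and only if its normal family is invertible. The operator may have any order, and no assumption is made on its indicial roots. We also determine which operators admit a Fredholm problem, and which admit a closed extension of maximal regularity.

When the indicial roots avoid the two critical lines we construct a trace map onto a Sobolev space of sections of the trace bundle. This extends the first order theorem of Krainer and Mendoza to all orders and adds its converse.
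\end{abstract}

\maketitle

\section{Introduction}

This paper gives a necessary and sufficient condition for a boundary value problem for an elliptic wedge operator to be Fredholm. The operator may have any order, and nothing is assumed about its indicial roots. The result extends the main theorem of Krainer and Mendoza \cite{KM16}, a sufficient condition for first order operators whose indicial roots stay off two lines. We begin by recalling the setting and that theorem.

Let $\M$ be a compact manifold whose boundary $\N$ fibers over a closed manifold $\Y$ of dimension $q\geq1$, with closed fibers $\Z_y$. Let $x$ be a defining function for $\N$. A wedge operator of order $m\geq1$ between Hermitian bundles $E$ and $F$ is an operator $A=x^{-m}P$ with $P\in\Diff^m_e(\M;E,F)$. This means that near $\N$
\begin{equation}\label{P}
P=\sum_{j+|\alpha|+|\beta|\leq m}a_{j\alpha\beta}(x,y,z)(x\partial_x)^j(xD_y)^\alpha\partial_z^\beta
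\end{equation}
with coefficients smooth up to $x=0$. We always assume that $A$ is $w$-elliptic, that is, that $P$ is elliptic as a polynomial in $x\partial_x$, $xD_y$, $\partial_z$, and elliptic in the interior. We let $A$ act in $L^2_b$, the $L^2$ space of a $b$-density. The spaces $x^{-\gamma}L^2_b$ are reduced to this one by conjugating $A$ with $x^\gamma$.

Boundary values are carried by terms $x^\lambda\phi(z)$, where $\lambda$ is an indicial root at $y\in\Y$ with $0<\re\lambda<m$. (In \cite{KM16}, $\lambda$ is written $i\sigma$.) High frequencies along $\Y$ are governed by the normal family $A_\wedge(\e)$, $\e\in T^*\Y\minus0$. The hypotheses of \cite{KM16} are that $m=1$ and that
\begin{gather}
\text{no indicial root lies on $\re\lambda=0$ or on $\re\lambda=m$,}\label{Lines}\\
\text{each $A_\wedge(\e)$ is injective on its minimal domain,}\label{Inj}\\
\text{each $A_\wedge(\e)$ is surjective on its maximal domain.}\label{Sur}
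\end{gather}
Under \eqref{Lines} the terms just mentioned form a vector bundle $\trb\to\Y$, the trace bundle. Krainer and Mendoza construct a trace map $\gamma_A$ with values in sections of $\trb$, and a Sobolev space $H^1_\trb$. They prove that the problem $Au=f$, $\Pi B\gamma_Au=v$ is Fredholm on $H^1_\trb$ if the pseudodifferential operator $B$ and the projection $\Pi$ satisfy a Shapiro--Lopatinskii condition. The case $m>1$ is left open there.

Two difficulties stand in the way of a general theorem. For $m>1$ the maximal domain cannot be localized along $\Y$, and each term $x^\lambda\phi$ generates further singular terms, which may resonate with other roots. If a root crosses one of the lines in \eqref{Lines}, there is no trace bundle. We therefore do not start from boundary values. We pose the problem in
\[
H^m_A=\{u\in H^m_b(\M;E):Au\in L^2_b\},
\]
and we define boundary operators $T$ through Green's formula (Definition~\ref{BoundaryOp}). Both notions make sense for every $A$. The main result, Theorem~\ref{Main}, states that
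\[
\begin{bmatrix}A\\ \Pi T\end{bmatrix}\text{ is Fredholm on }H^m_A
\iff
\begin{bmatrix}A_\wedge(\e)\\ \sigma(\Pi)(\e)T_\wedge(\e)\end{bmatrix}\text{ is invertible for all }\e.
\]
Theorem~\ref{Existence} adds that such a problem exists if and only if \eqref{Inj} and \eqref{Sur} hold and
\begin{equation}\label{Gap}
\text{for some $s>0$, no indicial root at any $y$ satisfies $0<\re\lambda\leq s$.}
\end{equation}
So \eqref{Inj} and \eqref{Sur} are necessary, while \eqref{Lines} is not. Roots may cross the line $\re\lambda=m$, and they may reach the line $\re\lambda=0$ from the left.

If \eqref{Lines} does hold, we construct for every $m$ a trace map that fits into an exact sequence
\[
0\to x^mH^m_e\to H^m_A\xrightarrow{\ \gamma_A\ }H^{m-\gen}(\Y;\trb)\to0,
\]
where $\gen=x\partial_x$; see Theorem~\ref{Trace}. Corollary~\ref{KMform} is then the theorem of \cite{KM16} for arbitrary order, together with its converse. For $m=1$ our space and trace map are those of \cite{KM16}. For $m>1$ the trace map depends on auxiliary choices, but $H^m_A$ does not.

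There remains the case in which \eqref{Gap} fails, where no problem of the above kind is Fredholm. Homogeneous conditions are still available. Theorem~\ref{Regular} shows that \eqref{Inj} and \eqref{Sur} alone are necessary and sufficient for $A$ to have a closed extension whose domain and adjoint domain lie in $H^m_b$. This extension can be chosen to be Fredholm.

The proofs share one idea. We invert the problem at a single weight barely above $0$, where the normal family acts between fixed spaces, and keep track of $m$ derivatives along $\Y$. The indicial operator is then used to raise the weight of the error. In this way the varying domains of the normal family never have to be trivialized.

\medskip
Mazzeo and Vertman \cite{MV} treat boundary value problems of arbitrary order when the relevant indicial roots are constant. Usula \cite{Us} does so for $0$-elliptic operators, and Seiler \cite{Se} describes natural domains on a half-space when the conormal symbols do not depend on $y$. The papers \cite{MV,Us} allow other pairs of weights and describe the structure of parametrices; we do not pursue either matter. For varying roots, the only Fredholm theorem of this kind beyond first order known to us is that for the Friedrichs extension in order two \cite{KM18}, which assumes \eqref{Lines} and more.

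We use the edge calculus of Mazzeo \cite{Ma}, the operator-valued symbols of Schulze \cite{Sch}, and, in Section~\ref{sec-Trace}, the trace bundle and variable order calculus of \cite{KM13,KM15}. The inversion at a single weight follows the pattern of \cite{Sch} and of Schulze and Seiler \cite{SS}. The successive correction of singular terms is familiar for cone operators \cite{GM}. Sobolev spaces defined, like $H^m_A$, by conormal derivatives together with the operator itself were used by Bera and Walpuski \cite{BW} for Dirac operators twisted by a ramified line bundle. The notion of regular extension is modeled on \cite{BB,BGS}, and abstract constructions of solvable extensions go back to Vishik \cite{Vi}.

\section{Wedge operators and their symbols}

We fix a collar $[0,2)\times\N$ on which the bundles, their metrics and the $b$-density are of product type. Other choices lead to the same spaces with equivalent norms. We put $\Z_y^\wedge=(0,\infty)\times\Z_y$. The symbol $\omega$ denotes a cut-off function of $x$, equal to $1$ near $0$ and supported in $x<1$. Bundles are omitted from the notation when they are clear.

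The indicial operator $\bP$ is obtained from \eqref{P} by keeping the terms with $\alpha=0$ and setting $x=0$ in the coefficients. It is a family of operators $\bP_y$ on the cones $\Z_y^\wedge$. In the collar,
\begin{equation}\label{PminusI}
P-\bP\in x\Diff_e+\textstyle\sum_ixD_{y_i}\Diff_e,\qquad P-\bP\in x\Diff_b^m.
\end{equation}
Replacing $x\partial_x$ by $\lambda$ in $\bP_y$ gives the indicial family $\widehat P_y(\lambda)$. It is elliptic with parameter along vertical lines and has a meromorphic inverse, whose poles are the indicial roots at $y$. Each vertical strip contains finitely many of them.

We call the line $\re\lambda=s$ \emph{free} at $y$ if it contains no root. This is an open condition on $y$. For a free line the Mellin transform gives an inverse
\[
\bP_{y,s}^{-1}:x^sH^k_b(\Z_y^\wedge)\to x^sH_b^{k+m}(\Z_y^\wedge),
\]
which is smooth in $y$ and commutes with dilations.

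The normal family at $\e=\eta\cdot dy$ is
\[
A_\wedge(\e)=x^{-m}P_\wedge(\e),\qquad P_\wedge(\e)=\sum a_{j\alpha\beta}(0,y,z)(x\partial_x)^j(x\eta)^\alpha\partial_z^\beta .
\]
With the unitary dilations $\kappa_\varrho\phi(x,z)=\phi(\varrho x,z)$ of $L^2_b(\Z_y^\wedge)$ it satisfies $A_\wedge(\varrho\e)=\varrho^m\kappa_\varrho A_\wedge(\e)\kappa_\varrho^{-1}$. The formal adjoint $A^\star$ is again a $w$-elliptic wedge operator. Its normal family is the formal adjoint of $A_\wedge$, and its roots are the numbers $m-\overline\lambda$.

\section{Spaces and domains}\label{sec-Spaces}

Unlabeled norms and inner products are those of $L^2_b$ or $L^2(\Y)$. The edge Sobolev spaces $H^k_e$ are based on $L^2_b$ and the vector fields $x\partial_x$, $x\partial_y$, $\partial_z$. The $b$-Sobolev spaces $H^r_b$ are based on $L^2_b$ and $x\partial_x$, $\partial_y$, $\partial_z$. We write $C_c^\infty$ for smooth sections with compact support in the interior. The maximal domain is $\Dom_{\max}(A)=\{u\in L^2_b:Au\in L^2_b\}$, and $\Dom_{\min}(A)$ is the closure of $C_c^\infty$ in it. The domains of $A_\wedge(\e)$ in $L^2_b(\Z_y^\wedge)$ are denoted $\Dom_{\max}(\e)$ and $\Dom_{\min}(\e)$.

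\begin{definition}
$H^m_A$ is the Hilbert space $\Dom_{\max}(A)\cap H^m_b(\M;E)$, with a norm equivalent to $\|u\|_{H^m_b}+\|Au\|$.
\end{definition}

Clearly $x^mH^m_e\subset H^m_A$. For a regular elliptic operator acting in $L^2$, this is the ordinary Sobolev space of order $m$, by partial hypoellipticity at the boundary.

We need auxiliary spaces with a weight $s$ and an order $r$. Put
\[
\B^{s,r}=x^sH_b^{r-s},\qquad \W^{s,r}=\{u:Lu\in\B^{s,r}\text{ for all }L\in\Diff_e\}.
\]
The dual of $\B^{s,r}$ is $\B^{-s,-r}$. The space $\W^{s,r}$ is a Fr\'echet space in which $C_c^\infty$ is dense. On a cone $\Z_y^\wedge$, let $\K^{k,s}_t$ be the completion of $C_c^\infty$ in the norm
\[
\sum_{i+j+|\beta|\leq k}\|x^{-s}\langle x\rangle^{t+i}(x\partial_x)^j\partial_z^\beta\phi\|,
\]
and let $\Sch^s=\Sch^s_y$ be the intersection of these spaces over $k$ and $t$. For $u$ supported in a boundary chart, with Fourier transform $\widehat u$ in $y$, the topology of $\W^{s,r}$ is given by the norms
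\begin{equation}\label{LocalNorm}
\Big(\int\langle\eta\rangle^{2r}\|\kappa_{\langle\eta\rangle}^{-1}\widehat u(\eta)\|^2_{\K^{k,s}_t}\,d\eta\Big)^{1/2}.
\end{equation}
Indeed, both descriptions say that all the functions $\langle\eta\rangle^{r-s}x^{-s}\langle x\eta\rangle^t(x\partial_x)^j\partial_z^\beta\widehat u$ are square integrable. It follows that
\[
\W^{s,s}=x^sH_e^\infty,\qquad \W^{s',r'}\subset\W^{s,r}\ \text{ if }s'\geq s,\ r'\geq r.
\]
Multiplication by $x^a$ raises both indices by $a$, and $D_y$ lowers $r$ by one. Since $x^\eps H_b^{r+\eps}$ embeds compactly in $H^r_b$,
\begin{equation}\label{Compact}
\text{if $s>0$ and $r'>r$, bounded sets of $\W^{s,r'}$ are precompact in $H^r_b$.}
\end{equation}

Let $\Psi^*_e$ be the small edge calculus. By \cite[Theorem 3.8]{Ma} there is $Q\in x^m\Psi_e^{-m}$ with
\[
\Theta=1-AQ\in\Psi_e^{-\infty},\qquad\Theta'=1-QA\in\Psi_e^{-\infty}.
\]
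Elements of $\Psi^0_e$ are bounded on each $x^sL^2_b$, and commutation with a $b$-vector field preserves $\Psi^k_e$ \cite[Section 3]{Ma}. By duality and interpolation, $\Psi_e^0$ therefore acts on every $\B^{s,r}$. Hence we have continuous maps
\begin{equation}\label{Small}
Q:L^2_b\to x^mH^m_e,\qquad Q:\W^{s,r}\to\W^{s+m,r+m},\qquad \Theta,\Theta':\B^{s,r}\to\W^{s,r}.
\end{equation}

\begin{definition}
An operator $L$ has \emph{order $\mu$ and type $(a,b)$} if it is continuous from $\W^{a,r}$ to $\W^{b,r-\mu}$ for all $r$. A \emph{symbol} of degree $\mu$ and type $(a,b)$ is a smooth family $\ell(\e):\Sch^a_y\to\Sch^b_y$ on $T^*\Y\minus0$ with $\ell(\varrho\e)=\varrho^\mu\kappa_\varrho\ell(\e)\kappa_\varrho^{-1}$. Its quantization is
\[
\Op(\ell)=\textstyle\sum_j\omega\psi_j\op(\chi\ell)\varphi_j\omega .
\]
Here $\varphi_j$ is a partition of unity subordinate to charts of $\Y$, $\psi_j$ is supported in the same chart and equals $1$ near $\supp\varphi_j$, $\chi$ excises $\eta=0$, and $\op$ is the usual quantization in $y$. We say that $L$ has the \emph{normal symbol} $L_\wedge=\ell$ if $L-\Op(\ell)$ has type $(a,b)$ and order less than $\mu$.

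Either side may instead be a Hermitian bundle $\target\to\Y$. On that side $\W^{\,\cdot,r}$ is replaced by $H^r(\Y;\target)$, $\Sch_y$ by $\target_y$, and $\kappa_\varrho$ and $\omega$ by $1$. An operator from $\Y$ to $\M$ that has a normal symbol, with target weight $b$, is a \emph{potential operator of weight $b$}.
\end{definition}

The next two statements are standard in substance. They are justified in Appendix~\ref{app}.

\begin{proposition}\label{Calculus}
\begin{enumerate}[(a)]
\item $\Op(\ell)$ has order $\mu$ and type $(a,b)$. Up to order $\mu-1$ it does not depend on the choices. Normal symbols multiply under composition.
\item For every $a$, the operator $A$ has order $m$, type $(a,a-m)$ and normal symbol $A_\wedge$. The operator $P-\omega\bP$ has order $0$, type $(a,a+1)$ and normal symbol $P_\wedge-\bP$.
\item If $K$ is a potential operator of order $\mu$ and weight $0$, then $K^*$ maps $H^r_b$ to $H^{r-\mu}(\Y)$ for all $r$, and has the normal symbol $K_\wedge^*$.
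\end{enumerate}
\end{proposition}

Fix $\e_0=\eta_0\cdot dy\neq0$ at the origin of a chart, and $\theta\in C_c^\infty(\R^q)$ of norm $1$ for the density frozen at the origin. For large $\varrho$ put
\[
U_\varrho\phi=\varrho^{q/4}\theta(\varrho^{1/2}y)e^{i\varrho y\cdot\eta_0}\omega\kappa_\varrho\phi .
\]

\begin{lemma}\label{Packets}
Let $\phi\in\Sch^a$ and $\varrho\to\infty$. Then $\varrho^{-r}U_\varrho\phi$ is bounded in $\W^{a,r}$. If $L$ has order $\mu$, type $(a,b)$ and a normal symbol, then
\[
\varrho^{-\mu-r}\big(LU_\varrho\phi-\varrho^\mu U_\varrho L_\wedge(\e_0)\phi\big)\to0\quad\text{in }\W^{b,r}.
\]
If $a\geq0$, then $U_\varrho\phi\to0$ weakly, $\|U_\varrho\phi\|\to\|\phi\|$, and, with $c>0$ independent of $\phi$,
\[
\limsup\varrho^m\|U_\varrho\phi\|_{H_b^{-m}}\leq c^{-1}\|\phi\|,\qquad
\liminf\varrho^{-m}\|U_\varrho\phi\|_{H_b^m}\geq c\|\phi\|.
\]
\end{lemma}

In particular, normal symbols are unique. We will often use the following iteration. Suppose that $u\in\W^{s,r_0}$ and $u=v+\Err u$, where $v\in\W^{s,r}$ and $\Err$ has type $(s,s)$ and negative order. Then finitely many substitutions give $u\in\W^{s,r}$, with a corresponding estimate.

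\section{The kernel bundle of the normal family}\label{sec-Kernel}

We recall three facts about $A_\wedge(\e)$, $\e\neq0$; see \cite[Section 5]{Ma}, \cite[Chapter 3]{Sch} and \cite[Section 4]{GKM}.
\begin{enumerate}
\item[(N1)] If $\phi\in\K^{0,s}_{t'}$ for some $t'$ and $A_\wedge(\e)\phi\in\K_t^{k,s-m}$, then $\phi\in\K_t^{k+m,s}$.
\item[(N2)] If $\re\lambda=s$ is free at $y$, then $A_\wedge(\e):\K_t^{k+m,s}\to\K_t^{k,s-m}$ is Fredholm for all $k$ and $t$.
\item[(N3)] If $\re\lambda=m$ is free at $y$, then $\Dom_{\min}(\e)=\K_0^{m,m}$.
\end{enumerate}
By (N1), the kernel in (N2) lies in $\Sch^s$, and the range has a complement in $C_c^\infty$ that does not depend on $k$ and $t$.

\begin{lemma}\label{Border}
Let $s\geq0$, let $\re\lambda=s$ be free at $y_0$, and let $\e_0\neq0$ lie over $y_0$. Consider a smooth family
\[
\begin{bmatrix}A_\wedge(\e)&k(\e)\\ \ell(\e)&0\end{bmatrix}:\Sch^s\oplus\C^{d'}\to\Sch^{s-m}\oplus\C^d,
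\]
where $k$ has values in $\Sch^{s-m}$ and $\ell$ is given by inner products with elements of $\Sch^0$. If it is bijective at $\e_0$, then it is bijective near $\e_0$, and its inverse is smooth. Such $k$ and $\ell$ exist, and one can take $d'=0$ if $A_\wedge(\e_0):\Sch^s\to\Sch^{s-m}$ is surjective.
\end{lemma}

\begin{proof}
By (N1) and (N2), bijectivity on these spaces is equivalent to bijectivity on any one pair of Hilbert spaces in (N2). There the family is smooth in norm, so invertibility is an open condition and the inverse is smooth. For existence, let $k$ span a complement of the range and let $\ell$ be bijective on the kernel.
\end{proof}

Let $\KK_\e$ be the kernel of $A_\wedge(\e)$ on $\Dom_{\max}(\e)$. For each single point $y$, the hypothesis of the next lemma holds for all small $s$.

\begin{lemma}\label{SmallWeight}
Let $0<s<1$, and suppose that no root at $y$ satisfies $0<\re\lambda\leq s$. Let $\e\in T_y^*\Y\minus0$.
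\begin{enumerate}[(a)]
\item If $\phi\in L^2_b(\Z_y^\wedge)$ vanishes for $x\geq1$ and $\bP_y\phi\in x^sL^2_b$, then
\[
\|x^{-s}\phi\|\leq\sup_{\re\lambda=s}\|\widehat P_y(\lambda)^{-1}\|\cdot\|x^{-s}\,\bP_y\phi\|.
\]
\item If $\phi\in\Dom_{\max}(\e)$ and $A_\wedge(\e)\phi\in\Sch^{s-m}$, then $\phi\in\Sch^s$. In particular $\KK_\e\subset\Sch^s$.
\item The range of $A_\wedge(\e)$ on $\Dom_{\max}(\e)$ is closed. It equals $L^2_b$ if and only if $A_\wedge(\e):\Sch^s\to\Sch^{s-m}$ is surjective.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The Mellin transform $\int x^{-\lambda}\phi\,dx/x$ is holomorphic in $\re\lambda<0$, with bounded $L^2$ norms on vertical lines. It equals $\widehat P_y(\lambda)^{-1}$ applied to the transform of $\bP_y\phi$. So it continues meromorphically to $\re\lambda<s$, with poles at most on $\re\lambda=0$. The $L^2$ bound excludes these poles. The Paley--Wiener theorem now gives the estimate.

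(b) By (N1), $\omega\phi\in H^m_b(\Z_y^\wedge)$. Hence $\bP_y(\omega\phi)\in x^sL^2_b$, and (a) gives $\omega\phi\in x^sL^2_b$. Apply (N1) again.

(c) We have $L^2_b\subset\K_{s-m}^{0,s-m}$ and $\K^{m,s}_{s-m}\subset L^2_b$. By (N2), the range on $\Dom_{\max}(\e)$ has finite codimension, so it is closed. It is all of $L^2_b$ if the operator in (N2) is surjective. Conversely, if it is all of $L^2_b$, then by (b) the closed range in (N2) contains the dense subspace $C_c^\infty$.
\end{proof}

By (c) and duality, \eqref{Inj} for $A$ is equivalent to \eqref{Sur} for $A^\star$.

\begin{proposition}\label{KernelBundle}
Assume \eqref{Sur}. Then $\dim\KK_\e$ is locally constant on $T^*\Y\minus0$ if and only if \eqref{Gap} holds. In that case the spaces $\KK_\e$ form a smooth vector bundle $\KK$ with fibers in $\Sch^s$ for small $s>0$.
\end{proposition}

\begin{proof}
Under \eqref{Gap}, Lemmas \ref{Border} and \ref{SmallWeight} give smooth local frames of $\KK$.

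Conversely, suppose the dimension is locally constant. Fix $\e_0$ over $y_0$, and choose $s$ as in Lemma~\ref{SmallWeight} at $y_0$. For $\e$ near $\e_0$, the map $A_\wedge(\e):\Sch^s\to\Sch^{s-m}$ is surjective, and its kernel has dimension $\dim\KK_{\e_0}=\dim\KK_\e$. Hence $\KK_\e\subset\Sch^s$.

Suppose that $\widehat P_y(\lambda)v=0$ at the base point $y$ of such an $\e$, with $v\neq0$ and $0<\re\lambda\leq s$. Then $\phi=\omega x^\lambda v$ lies in $L^2_b$ but not in $\Sch^s$, and $A_\wedge(\e)\phi\in\Sch^{s-m}$. Subtracting a solution in $\Sch^s$ of the same equation gives an element of $\KK_\e\minus\Sch^s$, a contradiction. So there are no such roots near $y_0$, and \eqref{Gap} follows because $\Y$ is compact.
\end{proof}

\begin{lemma}\label{Gain}
If \eqref{Gap} holds with $s<1$, then $H^m_A\subset x^sL^2_b$ continuously.
\end{lemma}

\begin{proof}
For $u\in H^m_A$, \eqref{PminusI} gives $\bP(\omega u)\in xL^2_b$. Apply Lemma~\ref{SmallWeight}(a) for almost every $y$, and integrate over $\Y$.
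\end{proof}

\section{Right parametrices}

The first construction improves the weight of an error and leaves its order unchanged. It needs no hypothesis beyond ellipticity.

\begin{lemma}\label{Formal}
Let $a,b\in\R$ and $0<\eps<1/2$. There is an operator $J$ of order $-m$ and type $(a-m,a-\eps)$ such that $1-AJ$ has order $0$ and type $(a-m,b)$. Both operators have normal symbols, for these types.
\end{lemma}

\begin{proof}
Cover $\Y$ by charts over each of which some line $\re\lambda=s_j\in(a-\eps,a)$ is free. Let $[\eta]\geq1$ be smooth and equal to $|\eta|$ for large $\eta$. Put
\[
n_j(y)=\omega\,\bP_{y,s_j}^{-1}\,x^m\omega:\Sch^{a-m}\to\Sch^{a-\eps},\qquad
J_0=\sum_j\omega\psi_j\op\big([\eta]^{-m}\kappa_{[\eta]}n_j(y)\kappa_{[\eta]}^{-1}\big)\varphi_j\omega .
\]
The operator
\[
1-x^{-m}\,\bP_yn_j(y)=1-\omega^2-x^{-m}[\bP_y,\omega]\,\bP_{y,s_j}^{-1}x^m\omega
\]
maps $\Sch^{a-m}$ into $\Sch^c$ for every $c$. Since $\bP$ does not differentiate in $y$, it acts on $J_0$ by acting on the symbols, up to terms supported in the interior. So $1-x^{-m}\omega\bP J_0$ has order $0$, type $(a-m,c)$ and a normal symbol, for every $c$. By Proposition~\ref{Calculus}(b), $1-AJ_0$ then has order $0$, type $(a-m,a-m+1-\eps)$ and a normal symbol.

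Let $J_0'$ be constructed in the same way for $a+1-\eps$ in place of $a$. The operator $J_0+J_0'(1-AJ_0)$ still has type $(a-m,a-\eps)$, and its error is $(1-AJ_0')(1-AJ_0)$. Each such step gains the weight $1-\eps$, so finitely many steps suffice.
\end{proof}

\begin{proposition}\label{Right}
Assume \eqref{Sur}, and let $0<a\leq1/2$. There are $\eps\in(0,a]$ and an operator $R$ of order $-m$ and type $(a-m,\eps)$, with a normal symbol, such that $1-AR$ has order $-m-1$ and type $(a-m,1)$.
\end{proposition}

\begin{proof}
Near each point of the cosphere bundle, Lemmas \ref{Border} and \ref{SmallWeight} give a smooth right inverse $\Sch^{s-m}\to\Sch^s$ of $A_\wedge$, for some $s\in(0,a]$. Take a finite cover, and let $2\eps$ be the least of the numbers $s$. A partition of unity and extension by homogeneity give a symbol $\ell$ of degree $-m$ and type $(a-m,2\eps)$ with $A_\wedge\ell=1$.

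Then $1-A\Op(\ell)$ has order $-1$ and type $(a-m,2\eps-m)$. Take $J$ of type $(2\eps-m,\eps)$ from Lemma~\ref{Formal}, with $b=1$, and put
\[
R_0=\Op(\ell)+J\big(1-A\Op(\ell)\big).
\]
The error $\Err=1-AR_0$ has order $-1$ and type $(a-m,1)$, so it can be iterated. Take $R=R_0(1+\Err+\dots+\Err^m)$.
\end{proof}

\section{Boundary operators and the trace map}\label{sec-Trace}

\begin{definition}\label{BoundaryOp}
A potential operator $K$ of order $0$ and weight $0$, from $\target$ to $F$, is \emph{adapted to $A^\star$} if $A^\star K$ is a potential operator of order $m$ and weight $0$. The associated \emph{boundary operator} is $T=K^*A-(A^\star K)^*$. Thus
\[
(Tu,v)=(Au,Kv)-(u,A^\star Kv),\qquad v\in C^\infty(\Y;\target).
\]
Its normal family is
\[
T_\wedge(\e)=K_\wedge(\e)^*A_\wedge(\e)-\big(A^\star_\wedge(\e)K_\wedge(\e)\big)^*:\Dom_{\max}(\e)\to\target_y.
\]
\end{definition}

By Proposition~\ref{Calculus}(c), $T$ is continuous as a map
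\begin{equation}\label{Tmaps}
T:H^m_A\to L^2(\Y;\target)\qquad\text{and}\qquad T:\Dom_{\max}(A)\to H^{-m}(\Y;\target).
\end{equation}
It vanishes on $C_c^\infty$, hence on $\Dom_{\min}(A)$. Likewise $T_\wedge(\e)$ vanishes on $\Dom_{\min}(\e)$. If $C$ is a classical operator of order $0$ on $\Y$, then $CT$ is the boundary operator associated with $KC^*$.

For the rest of this section we assume \eqref{Lines}. The results below serve to relate boundary operators to boundary values. They are not used in the proofs of Theorems \ref{Main}, \ref{Existence} and \ref{Regular}.

Let $\trb_y$ be the space of finite sums of terms $\phi(z)x^\lambda\log^kx$, $0<\re\lambda<m$, that are annihilated by $\bP_y$. By \cite{KM13} these spaces form a smooth bundle $\trb$. A section is smooth exactly when it is smooth in $(x,y,z)$ for $x>0$. The operator $\gen=x\partial_x$ is a smooth endomorphism of $\trb$, its eigenvalues are the roots in the strip, and $\kappa_\varrho=\varrho^\gen$ on $\trb$.

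Fix $\delta\in(0,1)$. We use the following facts from \cite{KM15}. To bundles with endomorphisms $(E_i,\agen_i)$ over $\Y$ belong Sobolev spaces $H^{r+\agen_i}$ and classes $\Psi^\mu_{1,\delta}(\Y;(E_1,\agen_1),(E_2,\agen_2))$ of operators mapping $H^{r+\agen_1}$ to $H^{r-\mu+\agen_2}$. A principal symbol is twisted homogeneous if $\sigma(\varrho\e)=\varrho^{\mu}\varrho^{-\agen_2}\sigma(\e)\varrho^{\agen_1}$. Such symbols multiply under composition, and elliptic operators have parametrices. If $\agen_1=\agen_2=0$, an operator with homogeneous principal symbol is classical up to lower order. Finally, any two endomorphisms of one bundle are connected by an invertible operator with twisted homogeneous symbol \cite[Theorem 6.9]{KM15}. We fix such an isomorphism
\[
\Lambda:H^r(\Y;\trb)\to H^{r-\gen}(\Y;\trb),\qquad r\in\R.
\]

Write $\X^b=\bigcup_rx^bH^r_b$. We regard a distributional section $\tau$ of $\trb$ also as a distribution on the collar.

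\subsection*{The extension operator}
Near any point, $\trb$ splits into spectral subbundles of $\gen$ with small clusters of eigenvalues. So there are finitely many charts $U_j$, trivial spectral subbundles $\trb_j\subset\trb|_{U_j}$ and numbers $a_j>0$ with the following properties. The eigenvalues on $\trb_j$ lie in a compact subset of $a_j<\re\lambda<a_j+1/4$ of diameter less than $\delta$. There are bundle maps $p_j:\trb\to\trb_j$, each a spectral projection times a function in $C_c^\infty(U_j)$, with $\sum p_j=1$.

Let $\psi_j\in C_c^\infty(U_j)$ equal $1$ near $\supp p_j$. On sections of $\trb_j$ put
\[
\Lambda_j=\psi_j\op\big(\chi|\eta|^\gen\big)\psi_j,\qquad K_j=\omega\psi_j\op\big(\chi\,\omega(x|\eta|)|\eta|^\gen\big)\psi_j.
\]
Since $\omega(x|\eta|)|\eta|^\gen\tau=\kappa_{|\eta|}(\omega\tau)$, the operator $K_j$ is a potential operator of order $0$ and weight $a_j$. Let $M_j$ be a parametrix of $\Lambda_j$ near $\supp p_j$, so that $(1-\Lambda_jM_j)p_j$ is smoothing. Define
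\[
\Ext_j=K_jM_jp_j+\omega(1-\Lambda_jM_j)p_j.
\]
This operator has three properties.
\begin{enumerate}
\item[(E1)] $\Ext_j\tau-\omega p_j\tau\in\X^b$ for all $b$. It is smooth and flat at $\N$ if $\tau$ is smooth. Indeed, $\omega(x|\eta|)-1$ is $(x|\eta|)^N$ times a smooth bounded function of $x|\eta|$, for every $N$.
\item[(E2)] $\Ext_j\Lambda$ is a potential operator of order $0$ and weight $a_j$, with symbol $\omega(x|\eta|)p_j\sigma(\Lambda)$. Indeed, $M_jp_j\Lambda$ is classical up to lower order.
\item[(E3)] $A\Ext_j\Lambda$ is a potential operator of order $m$ and weight $a_j+1-m$. Indeed, $\bP$ annihilates $\trb$, so $\bP(\omega\tau)$ vanishes near $x=0$; now use Proposition~\ref{Calculus}(b).
\end{enumerate}
Let $J_j$ be given by Lemma~\ref{Formal} with $a=a_j+1$, $\eps=1/8$ and $b=0$. If $m=1$, take $J_j=0$ instead. The extension operator is
\[
\Ext=\textstyle\sum_j(1-J_jA)\Ext_j.
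\]
Then $\Ext\Lambda$ is adapted to $A$. In particular $\Ext:H^{m-\gen}(\Y;\trb)\to H^m_A$ is continuous. Moreover, by (E1) and (E3),
\begin{equation}\label{Triangular}
\Ext\tau-\omega\tau\in\X^{a+7/8}\quad\text{if $p_j\tau=0$ whenever $a_j<a$.}
\end{equation}
We put $\Ext_\wedge=(\Ext\Lambda)_\wedge\,\sigma(\Lambda)^{-1}$.

\begin{lemma}\label{Weak}
For each $u\in\Dom_{\max}(A)$ there is a unique $\gamma_Au\in C^{-\infty}(\Y;\trb)$ with $u-\Ext\gamma_Au\in\X^m$. For each $\phi\in\Dom_{\max}(\e)$ there is a unique $\gamma_\wedge(\e)\phi\in\trb_y$ with $\phi-\Ext_\wedge(\e)\gamma_\wedge(\e)\phi\in\Dom_{\min}(\e)$.
\end{lemma}

\begin{proof}
Suppose that $0\leq b<m$, $u\in\X^b$ and $Pu\in\X^m$. By \eqref{PminusI}, $\bP(\omega u)\in\X^{\min(b+1,m)}$. Locally in $y$ choose free lines $\re\lambda=b_\pm$ with
\[
b-\tfrac18<b_-\leq b,\quad b_-\geq0,\qquad \min(b+\tfrac12,m)\leq b_+\leq\min(b+1,m).
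\]
This is possible by \eqref{Lines}. In the Mellin inversion formula for $\omega u$, move the contour from $b_-$ to $b_+$. The residues add up to
\[
\frac1{2\pi i}\oint x^\lambda\widehat P_y(\lambda)^{-1}h(\lambda)\,d\lambda,
\]
where $h$ is holomorphic with values in distributions on $\N$. For smooth $h$ this is a smooth section of $\trb$, so by continuity it is in general a distributional section.

A partition of unity on $\Y$ now gives $\tau$ with $u-\omega\tau\in\X^{\min(b+1/2,m)}$, and with $p_j\tau=0$ unless $a_j>b-3/8$. By \eqref{Triangular}, $u-\Ext\tau\in\X^{\min(b+1/2,m)}$. Also $P(u-\Ext\tau)\in\X^m$. Starting from $b=0$, we obtain existence in $2m$ steps.

For uniqueness, suppose that $\Ext\tau\in\X^m$ and $\tau\neq0$. Choose $j$ with $p_j\tau\neq0$ and $a_j$ least. By \eqref{Triangular}, the Mellin transform of $\omega\tau$ is holomorphic in $\re\lambda<\min(a_j+7/8,m)$. This half-plane contains the cluster of $\trb_j$. But $p_j\tau$ is recovered from a contour integral of that transform around the cluster, so $p_j\tau=0$. This is a contradiction.

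The same two arguments apply on the single cone $\Z_y^\wedge$, with normal symbols in place of operators. Together with (N1) and (N3) they give the second assertion.
\end{proof}

Each step of the construction is continuous and loses finitely many derivatives. So $\gamma_A$ is continuous from $\Dom_{\max}(A)$ to some $H^{-N}(\Y;\trb)$.

\begin{theorem}\label{Trace}
Assume \eqref{Lines}.
\begin{enumerate}[(a)]
\item The map $\gamma_A:\Dom_{\max}(A)\to H^{-\gen}(\Y;\trb)$ is continuous.
\item The sequence
\[
0\to x^mH^m_e\to H^m_A\xrightarrow{\ \gamma_A\ }H^{m-\gen}(\Y;\trb)\to0
\]
of continuous maps is exact, and is split by $\Ext$.
\item There are a boundary operator $\Gamma$ and a classical operator $C$ of order $-m$ such that $\Lambda^{-1}\gamma_A-C\Gamma:H^m_A\to H^m(\Y;\trb)$ is compact and $\sigma(C)\Gamma_\wedge=\sigma(\Lambda)^{-1}\gamma_\wedge$.
\end{enumerate}
\end{theorem}

\begin{proof}
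The operator $A^\star$ also satisfies \eqref{Lines}. Let $K$ be its analogue of $\Ext\Lambda$, and let $\Gamma=K^*A-(A^\star K)^*$. The operator $\Gamma\Ext\Lambda$ on $\Y$ has order $m$ and the symbol $\Gamma_\wedge\Ext_\wedge\sigma(\Lambda)$. The Green form pairs the quotients $\Dom_{\max}/\Dom_{\min}$ of $A_\wedge(\e)$ and $A_\wedge^\star(\e)$ nondegenerately, because the minimal extension of each is the adjoint of the maximal extension of the other. By Lemma~\ref{Weak} for $A$ and $A^\star$, the symbol is therefore invertible. Let $C$ be classical with the inverse symbol. Then $\sigma(C)\Gamma_\wedge=\sigma(\Lambda)^{-1}\gamma_\wedge$.

The formula for $\Gamma$ is continuous on each $x^mH^r_b$ and vanishes on $C_c^\infty$. So $\Gamma$ vanishes on $\X^m$, and $\Gamma u=\Gamma\Ext\gamma_Au$. Consequently
\[
\Lambda^{-1}\gamma_A=C\Gamma+\Err\Lambda^{-1}\gamma_A
\]
with $\Err$ of negative order. By iteration and \eqref{Tmaps}, $\Lambda^{-1}\gamma_A$ maps $\Dom_{\max}(A)$ to $L^2$ and $H^m_A$ to $H^m$, continuously. This proves (a) and (c).

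By uniqueness in Lemma~\ref{Weak}, $\gamma_A\Ext=1$ and $\gamma_A$ vanishes on $x^mH^m_e$. It remains to show that $u\in H^m_A\cap\X^m$ implies $u\in x^mH^m_e$. Apply Lemma~\ref{Border} with $s=m$ and use a partition of unity on the cosphere bundle. This gives symbols $g$ and $c$ of type $(0,m)$, of degrees $-m$ and $0$, with $gA_\wedge+c=1$ on $\Sch^m$.

Put $u'=\Theta'u=u-QAu$. By \eqref{Small}, $u'\in\W^{0,m}\cap\W^{m,r}$ for some $r$, and $Au'=\Theta Au\in\W^{0,0}$. We have
\[
u'=\Op(g)Au'+\Op(c)u'+\Err u'
\]
with a new error $\Err$ of type $(m,m)$ and negative order. The first two terms lie in $\W^{m,m}$. By iteration $u'\in\W^{m,m}$, and hence $u\in x^mH^m_e$.
\end{proof}

\begin{proposition}\label{FirstOrder}
If $m=1$ and \eqref{Lines} and \eqref{Inj} hold, then $H^1_A$ is the space $H^1_\trb$ of \cite{KM16}, and $\gamma_A$ is the trace map defined there.
\end{proposition}

\begin{proof}
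Consider the sections $u=u_0+\omega\tau$, with $u_0$ smooth and flat at $\N$ and $\tau\in C^\infty(\Y;\trb)$. In \cite{KM16} the trace of $u$ is $\tau$, and $H^1_\trb$ is the completion of these sections in the norm $\|u\|+\|Au\|+\|\tau\|_{H^{1-\gen}}$. By (E1), $\gamma_Au=\tau$. By Theorem~\ref{Trace}(b), these sections are dense in $H^1_A$.

Under the stated hypotheses the graph norm is equivalent on $xH^1_e$ to the norm of that space \cite[Theorem 4.4]{GKM}. Applying this to $u-\Ext\tau$ shows that the two norms of $u$ are equivalent.
\end{proof}

\section{Boundary value problems}\label{sec-BVP}

We drop the assumption \eqref{Lines}. Let $T$ be a boundary operator with values in a bundle $\target$. Let $\Pi$ be a bounded projection in $L^2(\Y;\target)$ that differs by a compact operator from a classical operator $\Pi_0$ of order $0$. The symbol $\sigma(\Pi)=\sigma(\Pi_0)$ is a projection, and we denote its range bundle by $\target_\Pi$. The boundary value problem is the operator
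\begin{equation}\label{BVP}
\A=\begin{bmatrix}A\\ \Pi T\end{bmatrix}:H^m_A\to L^2_b(\M;F)\oplus\Pi L^2(\Y;\target).
\end{equation}

\begin{theorem}\label{Main}
Let $A$ be a $w$-elliptic wedge operator of any order $m\geq1$. The operator \eqref{BVP} is Fredholm if and only if
\begin{equation}\label{NormalBVP}
\begin{bmatrix}A_\wedge(\e)\\ \sigma(\Pi)(\e)T_\wedge(\e)\end{bmatrix}:\Dom_{\max}(\e)\to L^2_b(\Z_y^\wedge;F)\oplus\target_{\Pi,\e}
\end{equation}
is bijective for every $\e\in T^*\Y\minus0$.
\end{theorem}

Bijectivity of \eqref{NormalBVP} means that \eqref{Sur} holds and that $\sigma(\Pi)T_\wedge$ maps $\KK_\e$ isomorphically onto $\target_{\Pi,\e}$. It implies \eqref{Inj}, because $T_\wedge$ vanishes on $\Dom_{\min}(\e)$. It implies \eqref{Gap} by Proposition~\ref{KernelBundle}.

We give two consequences and an example before the proof.

\begin{corollary}\label{KMform}
Assume \eqref{Lines}. Let $B\in\Psi^\mu_{1,\delta}(\Y;(\trb,-\gen),(\target,\agen))$, and let $\Pi=\Pi^2\in\Psi^0_{1,\delta}(\Y;(\target,\agen),(\target,\agen))$, both with twisted homogeneous principal symbols. Then
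\[
\begin{bmatrix}A\\ \Pi B\gamma_A\end{bmatrix}:H^m_A\to L^2_b(\M;F)\oplus\Pi H^{m-\mu+\agen}(\Y;\target)
\]
is Fredholm if and only if \eqref{Inj} and \eqref{Sur} hold and $\sigma(\Pi B)(\e)$ maps $\gamma_\wedge(\e)\KK_\e$ isomorphically onto $\rg\sigma(\Pi)(\e)$ for every $\e\neq0$.
\end{corollary}

\begin{proof}
Let $\Lambda':H^{m-\mu+\agen}\to L^2$ be an invertible operator of the calculus with twisted homogeneous symbol. The operators $\Lambda'\Pi\Lambda'^{-1}$ and $\Lambda'B\Lambda$ are classical up to lower order. By Theorem~\ref{Trace}(c), $\Lambda'B\gamma_A$ differs by a compact operator from a boundary operator with normal family $\sigma(\Lambda')\sigma(B)\gamma_\wedge$. Apply Theorem~\ref{Main}, and recall that the kernel of $\gamma_\wedge(\e)$ is $\Dom_{\min}(\e)$.
\end{proof}

By Proposition~\ref{FirstOrder}, the sufficiency part for $m=1$ is the main theorem of \cite{KM16}.

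\begin{theorem}\label{Existence}
There are $\target$, $T$ and $\Pi$ for which \eqref{BVP} is Fredholm if and only if \eqref{Inj}, \eqref{Sur} and \eqref{Gap} hold. In that case one can take $\Pi=1$ if and only if $\KK$ is isomorphic to the pull-back of a bundle over $\Y$.
\end{theorem}

\begin{proof}
Necessity follows from Theorem~\ref{Main} and the remarks after it. Conversely, assume the three conditions. Then $\KK$ is a smooth bundle with fibers in $\Sch^s$ for some $s>0$. Choose a bundle $\target$ and a smooth surjection $n(\e):\target_y\to\KK_\e$ over the cosphere bundle. A trivial bundle of large rank will do, and if $\KK$ is a pull-back we take $n$ bijective. Extend $n$ to a symbol of degree $m$.

By \eqref{Inj}, Proposition~\ref{Right} applies to $A^\star$ and gives a parametrix $R'$. Put $K=R'\Op(n)$. Then
\[
A^\star K=\Op(n)-(1-A^\star R')\Op(n)
\]
is a potential operator of weight $0$ with symbol $n$. So $K$ is adapted to $A^\star$. The associated boundary operator satisfies $T_\wedge=-n^*$ on $\KK$, so $T_\wedge$ maps $\KK$ isomorphically onto the bundle $(\ker n)^\perp$.

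Let $\Pi_0$ be selfadjoint and classical, with the orthogonal projection onto this bundle as its symbol. Let $\Pi$ be its spectral projection for $[1/2,\infty)$. If $n$ is bijective, take $\Pi=\Pi_0=1$. Now apply Theorem~\ref{Main}.
\end{proof}

\begin{example}\label{Bessel}
Let $\Z_y$ be a point, let $\Y$ be connected, and let $\lambda_1\leq\lambda_2$ be smooth real functions on $\Y$. Let $A$ be elliptic and, near the boundary, equal to
\[
-x^{-2}\big(x\partial_x-\lambda_1(y)\big)\big(x\partial_x-\lambda_2(y)\big)+\Delta_\Y,\qquad\Delta_\Y\geq0.
\]
The decaying solution of $A_\wedge(\e)\phi=0$ is $x^{(\lambda_1+\lambda_2)/2}K_\nu(x|\e|)$, with the Macdonald function of order $\nu=(\lambda_2-\lambda_1)/2$. At $x=0$ it behaves like $x^{\lambda_1}$, up to a logarithm. It lies in $L^2_b$ when $\lambda_1>0$, and in the minimal domain when $\lambda_1\geq2$ (see \cite{GM}). So \eqref{Inj} means $\lambda_1<2$, and by duality \eqref{Sur} means $\lambda_2>0$. Assume both.

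If $\lambda_1>0$ everywhere, one scalar boundary condition gives a Fredholm problem. This is so even if $\lambda_2$ crosses $2$, in which case there is no trace bundle. If $\lambda_1\leq0$ everywhere, then $A:H^2_A\to L^2_b$ is Fredholm with no boundary condition. In the remaining case \eqref{Gap} fails and no problem \eqref{BVP} is Fredholm, but Theorem~\ref{Regular} below applies.
\end{example}

\subsubsection*{Proof of Theorem~\ref{Main}}
Write $T=K^*A+S$ with $S=-(A^\star K)^*$. Since $\Pi K^*:L^2_b\to\Pi L^2$ is bounded, a row operation replaces $T$ by $S$ in \eqref{BVP}. In the same way it replaces $T_\wedge$ by $S_\wedge$ in \eqref{NormalBVP}. We make these replacements. The operator $S:H^m_b\to L^2(\Y;\target)$ is bounded, and it has a normal symbol of degree $m$ on every weight $s\geq0$.

\smallskip
\emph{Sufficiency.} Assume that \eqref{NormalBVP} is bijective. Then \eqref{Gap} holds with some $s\leq1/2$. By Lemma~\ref{SmallWeight},
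\[
\begin{bmatrix}A_\wedge\\ \sigma(\Pi)S_\wedge\end{bmatrix}:\Sch^s\to\Sch^{s-m}\oplus\target_\Pi
\]
is bijective. By Lemma~\ref{Border} its inverse $[\,g\ \ h\,]$ is a symbol of degree $-m$. We extend $h$ to $\target$ by $h=h\sigma(\Pi)$. Then
\begin{equation}\label{Inverse}
\begin{gathered}
gA_\wedge+h\sigma(\Pi)S_\wedge=1,\qquad A_\wedge g=1,\qquad A_\wedge h=0,\\
\sigma(\Pi)S_\wedge g=0,\qquad\sigma(\Pi)S_\wedge h=\sigma(\Pi).
\end{gathered}
\end{equation}

Let $u\in H^m_A$, and write $u=QAu+u'$ with $u'=\Theta'u$. By Lemma~\ref{Gain} and \eqref{Small}, $u'\in\W^{s,s}$. Moreover $Au'=\Theta Au\in\W^{0,0}\subset\W^{s-m,0}$, and $Su'\in L^2$. The first identity in \eqref{Inverse} gives
\[
u'=\Op(g)Au'+\Op(h)\Pi_0Su'+\Err u',
\]
with $\Err$ of type $(s,s)$ and negative order. The first two terms lie in $\W^{s,m}$. By iteration, $u\mapsto u'$ is continuous from $H^m_A$ to $\W^{s,m}$. By \eqref{Compact}, $u\mapsto\Err u'$ is then compact from $H^m_A$ to $H^m_b$. Since $Su'=Su-SQAu$, we obtain
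\[
\|u\|_{H^m_A}\leq C\big(\|Au\|+\|\Pi Su\|+\|(\Pi-\Pi_0)Su\|+\|\Err u'\|_{H^m_b}\big).
\]
The last two terms are norms of compact operators applied to $u$. So $\A$ has finite-dimensional kernel and closed range.

Now let $(f,v)\in L^2_b\oplus\Pi L^2$. Take $J$ from Lemma~\ref{Formal} with $a=s$, $\eps=s/2$ and $b=1$. Define
\begin{gather*}
u_0=Qf,\qquad v_1=v-\Pi_0Su_0,\qquad u_1=\Op(g)\Theta f+\Op(h)v_1,\\
f_1=\Theta f-Au_1,\qquad u_2=Jf_1,\qquad u=u_0+u_1+u_2.
\end{gather*}
Then $u_1\in\W^{s,m}$. By \eqref{Inverse} there is $r>0$ such that $f_1\in\W^{s-m,r}$ and $\Pi_0Su_1-\Pi_0v_1\in H^r$. Hence $u_2\in\W^{s/2,m+r}$, $Su_2\in H^r$, and
\[
f-Au=(1-AJ)f_1\in\W^{1,r}.
\]
All these elements depend continuously on $(f,v)$. Thus $(f,v)\mapsto u$ is bounded into $H^m_A$, and $f-Au$ depends compactly on $(f,v)$. Modulo compact terms we also have
\[
\Pi Su\equiv\Pi_0Su_0+\Pi_0v_1\equiv\Pi_0v\equiv v.
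\]
So $\A$ has a right inverse modulo compact operators, and is Fredholm.

\smallskip
\emph{Necessity of surjectivity.} Assume that $\A$ is Fredholm, and fix $\e_0\neq0$. Let $\psi\in C_c^\infty(\Z^\wedge_{y_0};F)$ and $w\in\rg\sigma(\Pi)(\e_0)^*$. On the target space of $\A$ consider the functionals
\[
\xi_\varrho(f,v)=(f,U_\varrho\psi)+(v,U_\varrho w).
\]
They are bounded and tend weakly to zero. Since $\Pi^*U_\varrho w-U_\varrho w\to0$, we have $\liminf\|\xi_\varrho\|\geq c(\|\psi\|+|w|)$. The range of $\A$ is closed and of finite codimension, so $\limsup\|\xi_\varrho\|\leq C\limsup\|\xi_\varrho\circ\A\|$. Now
\[
\xi_\varrho(\A u)=(u,A^\star U_\varrho\psi+S^*\Pi^*U_\varrho w),
\]
and $S^*=-A^\star K$ is a potential operator of order $m$ and weight $0$. By Lemma~\ref{Packets}, the second entry equals $\varrho^mU_\varrho(A^\star_\wedge(\e_0)\psi+S_\wedge(\e_0)^*w)+o(1)$ in $H_b^{-m}$. The same lemma then gives
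\[
\|\psi\|+|w|\leq C\|A_\wedge^\star(\e_0)\psi+S_\wedge(\e_0)^*w\|,
\]
with $C$ independent of $\psi$ and $w$. The estimate extends to $\psi$ in the minimal domain of $A^\star_\wedge(\e_0)$. It says that the adjoint of the closed operator \eqref{NormalBVP} is bounded below. Hence \eqref{NormalBVP} is surjective. In particular \eqref{Sur} holds.

\smallskip
\emph{Necessity of injectivity.} Suppose that $0\neq\phi\in\KK_{\e_0}$ and $\sigma(\Pi)S_\wedge(\e_0)\phi=0$. By Lemma~\ref{SmallWeight}, $\phi\in\Sch^a$ for some $a\in(0,1/2]$. Let $R$ be given by Proposition~\ref{Right} for this $a$. Put
\[
u_\varrho=\varrho^{-m}U_\varrho\phi,\qquad u'_\varrho=u_\varrho-RAu_\varrho.
\]
By Lemma~\ref{Packets}, $u_\varrho$ is bounded in $\W^{a,m}$ and $Au_\varrho\to0$ in $\W^{a-m,0}$. Therefore $RAu_\varrho\to0$ in $H^m_b$, and $Au_\varrho'=(1-AR)Au_\varrho\to0$ in $L^2_b$. Also $Su'_\varrho=U_\varrho S_\wedge(\e_0)\phi+o(1)$, so $\Pi Su'_\varrho\to0$.

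Thus $u_\varrho'$ is bounded in $H^m_A$ and $\A u'_\varrho\to0$. Since $u'_\varrho\to0$ in $L^2_b$, it tends weakly to zero in $H^m_A$. As $\A$ is Fredholm, it must tend to zero in norm. But $\liminf\|u'_\varrho\|_{H^m_b}\geq c\|\phi\|>0$. This contradiction completes the proof. \qed

\section{Regular extensions}

Call a closed extension of $A$, with domain $\Dom_{\min}(A)\subset\Dom\subset\Dom_{\max}(A)$, \emph{regular} if both $\Dom$ and the domain $\Dom^*$ of its adjoint are contained in $H^m_b$. The following theorem involves no condition on the indicial roots.

\begin{theorem}\label{Regular}
A $w$-elliptic wedge operator has a regular extension if and only if \eqref{Inj} and \eqref{Sur} hold. In that case it has a regular extension that is Fredholm and for which $\Dom$ and $\Dom^*$ embed compactly in $L^2_b$.
\end{theorem}

\begin{proof}
If there is a regular extension, the closed graph theorem gives $\|u\|_{H^m_b}\leq C(\|Au\|+\|u\|)$ on $C_c^\infty$. Insert $u=U_\varrho\phi$ with $\phi\in C_c^\infty$. Lemma~\ref{Packets} yields $\|\phi\|\leq C'\|A_\wedge(\e_0)\phi\|$, which proves \eqref{Inj}. The same argument for $A^\star$ proves \eqref{Sur}.

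Conversely, assume both conditions, and let $a=1/2$. We first construct a right inverse modulo finite rank. With $R$ from Proposition~\ref{Right}, put $V_0=Q+R\Theta$. Then $AV_0=1-\Phi_0$ with $\Phi_0=(1-AR)\Theta$. For $L\in\Diff_e$ we have $\Theta L\in\Psi_e^{-\infty}$, so
\begin{equation}\label{Residual}
\Phi_0L:\B^{a-m,-m}\to\W^{1,1}.
\end{equation}
Since $L^2_b\subset\B^{a-m,-m}$, the operator $\Phi_0$ is compact on $L^2_b$. Write $\Phi_0=\Phi_1+\Phi_2$, where $\Phi_1$ has finite rank and a kernel in $C_c^\infty$, and $\|\Phi_2\|<1$ on $L^2_b$. The operator $Z=\Phi_2+\Phi_2(1-\Phi_2)^{-1}\Phi_2$ also has the property \eqref{Residual}, and $(1-\Phi_2)(1+Z)=1$.

Put $V=V_0(1+Z)$. Then $AV=1-\Phi$, where $\Phi=\Phi_1(1+Z)$ has finite rank and is continuous on $\B^{a-m,-m}$. Moreover
\begin{equation}\label{Vflat}
(V-Q)L:\B^{a-m,r}\to\W^{\eps,r+m},\qquad -m\leq r\leq0,\quad L\in\Diff_e.
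\end{equation}
Let $V'$ be constructed in the same way for $A^\star$, with the same $\eps$. Put
\[
\mathcal F=L^2_b+\W^{a-m,0},\qquad\mathcal H=x^mH^m_e+\W^{\eps,m}\subset H^m_b\cap x^\eps H^m_e.
\]
By \eqref{Small} and the construction, $V$ and $V'$ map $\mathcal F$ to $\mathcal H$. Dualizing \eqref{Vflat} at $r=-m$ shows that
\[
V^*,\ V'^*:L^2_b\to x^mH^m_e+\W^{m-a,m}\subset\mathcal H.
\]
Since $-a\geq a-m$, the operators $AV'^*$ and $A^\star V^*$ map $L^2_b$ to $\mathcal F$. Hence
\[
G=V+V'^*-VAV'^*\qquad\text{and}\qquad G'=V'+V^*-V'A^\star V^*
\]
map $L^2_b$ to $\mathcal H$. We have $AG=1-\Phi(1-AV'^*)$, and similarly for $G'$. So
\[
AG=1-\Xi,\qquad A^\star G'=1-\Xi',
\]
where $\Xi$ and $\Xi'$ are bounded operators of finite rank on $L^2_b$.

We claim that $G'=G^*$. For $f,f'\in C_c^\infty$, both $V'^*f$ and $V^*f'$ lie in $x^{m-a}H_e^\infty$. By \eqref{Small} and \eqref{Vflat}, $V$ and $V'$ are continuous from $x^{-a}H^\infty_e$ to $L^2_b$. Since $C_c^\infty$ is dense in these spaces and $2(m-a)\geq m$,
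\[
(VAV'^*f,f')=(AV'^*f,V^*f')=(V'^*f,A^\star V^*f')=(f,V'A^\star V^*f').
\]
This proves the claim. Taking adjoints, we get $GAv=v-\Xi'^*v$ for $v\in C_c^\infty$. The finite-dimensional space $\rg\Xi'^*$ equals $\Xi'^*(C_c^\infty)$, so it lies in $\mathcal H\cap\Dom_{\max}(A)$. Likewise $\rg\Xi^*\subset\mathcal H$.

Define $\Dom=\rg G+\rg\Xi'^*$. It contains $C_c^\infty$ and is contained in $\mathcal H\cap\Dom_{\max}(A)$. Because $AG=1-\Xi$, the map $G:L^2_b\to\Dom_{\max}(A)$ has closed range. So $\Dom$ is closed in the graph norm. For the same reason $A$ is Fredholm on $\Dom$.

Finally, let $v\in\Dom^*$. Then $(AGf,v)=(Gf,A^\star v)$ for all $f\in L^2_b$, that is,
\[
v=G'A^\star v+\Xi^*v\in\mathcal H.
\]
So the extension is regular. Both domains embed continuously in $x^\eps H^m_e$ by the closed graph theorem, and hence compactly in $L^2_b$.
\end{proof}

\appendix

\section{Operators with twisted homogeneous symbols}\label{app}

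Proposition~\ref{Calculus} is the leading order part of Schulze's calculus of operator-valued symbols; see \cite[Section 3.2]{Sch}, or the summary in \cite[Appendix A]{KM16}. We recall the arguments, since our fibers $\Sch^a$ are Fr\'echet spaces.

Smoothness of a symbol means that, in local trivializations, each derivative is bounded locally uniformly from some norm of $\Sch^a$ to any given norm of $\Sch^b$. Let $\tilde\ell=\psi\chi\ell$ in a chart. By homogeneity, for each $\alpha$, $\beta$ and each norm of $\Sch^b$ there is a norm of $\Sch^a$ such that
\begin{equation}\label{SymbolEst}
\|\kappa_{\langle\eta\rangle}^{-1}\partial_y^\alpha\partial_\eta^\beta\tilde\ell(y,\eta)\kappa_{\langle\eta\rangle}\|\leq C\langle\eta\rangle^{\mu-|\beta|}.
\end{equation}

Let $\hat\ell(\zeta,\eta)$ be the normalized Fourier transform of $\tilde\ell$ in $y$. Then
\[
\op(\tilde\ell)=\int e^{iy\cdot\zeta}\,\hat\ell(\zeta,D_y)\,d\zeta .
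\]
On each $\K^{k,s}_t$ the norm of $\kappa_\varrho$ is at most a power of $\varrho+\varrho^{-1}$. So multiplication by $e^{iy\cdot\zeta}$ is bounded in each norm \eqref{LocalNorm}, with a bound polynomial in $\zeta$. By \eqref{SymbolEst}, the multipliers $\hat\ell(\zeta,D_y)$ have order $\mu$, with bounds decreasing faster than any prescribed power of $\zeta$. This proves continuity. Next,
\[
\big[\hat\ell(\zeta,D_y),e^{iy\cdot\zeta'}\big]=e^{iy\cdot\zeta'}\big(\hat\ell(\zeta,D_y+\zeta')-\hat\ell(\zeta,D_y)\big)
\]
has order $\mu-1$, with bounds polynomial in $\zeta'$. Inserting this in the integral gives the rules for products and adjoints. In each estimate one first fixes the target norm, and then needs only finitely many of the bounds \eqref{SymbolEst}.

The same remark applies to the usual proof of invariance under changes of coordinates on $\Y$. A change of trivialization of the fibration or of the bundles is composition with a symbol that is independent of $\eta$ and commutes with $\kappa_\varrho$. Multiplication by $1-\omega$, and changes of $\chi$, contribute operators of order $-\infty$.

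Part (b) follows from \eqref{P} and \eqref{PminusI}: replacing a coefficient by its value at $x=0$ leaves a factor $x$, which has order $-1$ and raises the weight by one. The mapping property in (c) is dual to $K:H^{\mu-r}\to\W^{0,-r}\subset H_b^{-r}$. The same duality applies to the lower order part of $K$.

Lemma~\ref{Packets} is the usual oscillatory test. The function $U_\varrho\phi$ is supported in $|y|\leq C\varrho^{-1/2}$. Its Fourier transform is a Schwartz function of $\varrho^{-1/2}(\eta-\varrho\eta_0)$ times $\omega\kappa_\varrho\phi$. Together with \eqref{LocalNorm}, this gives the bound in $\W^{a,r}$. For $y=O(\varrho^{-1/2})$ and $\eta-\varrho\eta_0=O(\varrho^{1/2})$ we have
\[
\varrho^{-\mu}\kappa_\varrho^{-1}\ell(y,\eta)\kappa_\varrho=\ell(y,\eta/\varrho)=\ell(0,\eta_0)+O(\varrho^{-1/2}).
\]
The remaining frequencies are controlled by \eqref{SymbolEst} and the rapid decay. This gives the limit formula for $\Op(\ell)$, and terms of lower order are negligible by the bound just proved. The last two inequalities follow by comparing the norms of $H_b^{\pm m}$ in a chart with $\|\langle D_y\rangle^{\pm m}\cdot\|$.

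\end{document}
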